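\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\newcommand{\te}{\theta}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\pd}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\arccosh}{arccosh}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title{Spectral determination of polygons without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that semi-regular polygons, and in particular regular ones, are determined by their Dirichlet or Neumann spectrum among all piecewise smooth planar domains with straight corners. These domains need not be convex or simply connected, so the convexity hypothesis in a theorem of Enciso and G\'omez-Serrano can be dropped. The same holds for every triangle, every rectangle and, for each $n\geq5$, a nonempty open set of $n$-gons. In the Dirichlet case these polygons are also determined among all convex domains, with no regularity assumption. The main step is to show that the length of the shortest closed billiard orbit, diffractive or not, is a spectral invariant of an arbitrary polygon.
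\end{abstract}
\maketitle

\section{Introduction}

Kac's inverse spectral problem~\cite{Kac} asks which bounded planar domains can be recovered, up to congruence, from the eigenvalues of their Dirichlet or Neumann Laplacian. Some cannot: Gordon, Webb and Wolpert~\cite{GWW} constructed isospectral polygons that are not congruent. Their examples are non-convex.

Positive results usually restrict the competing domains. Disks need no restriction, by the isoperimetric inequality. Ellipses of small eccentricity are determined among smooth domains~\cite{HZ}, and generic analytic domains with a reflection symmetry are determined within their class~\cite{Zelditch}. Triangles are determined among triangles~\cite{Durso,GM}, and non-obtuse trapezoids among non-obtuse trapezoids~\cite{HLR}.

The closest result to ours is due to Enciso and G\'omez-Serrano~\cite{EGS}. They call a polygon \emph{semi-regular} if it is circumscribed about a circle and has equal angles, with at most one exception, which is larger than the others. They proved that a \emph{convex} piecewise smooth domain with straight corners that has the Dirichlet or Neumann spectrum of a semi-regular polygon is congruent to it. (A corner is \emph{straight} if the boundary near it consists of two segments.) Looi and Sher~\cite{LS} recently removed the straightness assumption in the Dirichlet case. They showed that a piecewise smooth domain with the Dirichlet spectrum of a polygon is a polygon, provided that it is \emph{admissible}. This means that $(\pi-\te)(\kappa_++\kappa_-)\geq0$ at each corner, where $\te$ is the interior angle and $\kappa_\pm$ are the one-sided curvatures. To identify that polygon one still needed convexity. To our knowledge, it was not known whether a square or a triangle can be isospectral to a non-convex polygon.

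In this paper we remove the convexity hypothesis and enlarge the family of polygons that can be heard. For us a \emph{piecewise smooth domain} is a bounded connected open set whose boundary consists of finitely many disjoint piecewise $C^\infty$ Jordan curves, with interior angles in $(0,2\pi)$. It is a \emph{polygon} if these curves are piecewise linear. Thus polygons may have reflex angles and holes. Sides are closed segments, and vertices have angle different from~$\pi$.

\begin{theorem}\label{T.main}
Let $P$ be
\begin{enumerate}
\item[(a)] a semi-regular polygon, a triangle or a rectangle, or
\item[(b)] an $n$-gon, $n\geq5$, that is sufficiently close to a regular $n$-gon and has pairwise distinct side lengths and pairwise distinct angles.
\end{enumerate}
Then any piecewise smooth domain with straight corners that has the same Dirichlet spectrum or the same Neumann spectrum as~$P$ is congruent to~$P$. In the Dirichlet case, this is also true of any admissible piecewise smooth domain and of any bounded convex domain.
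\end{theorem}

We make no claim about non-admissible domains, or about curved corners in the Neumann case.

The heat trace of a polygon~$Q$ with angles~$\te_p$ satisfies~\cite{BS,Mardby}
\begin{equation}\label{heat}
\sum_k e^{-\lambda_kt}=\frac{|Q|}{4\pi t}+\ep\frac{|\pd Q|}{8\sqrt{\pi t}}+\frac{S(Q)}{24\pi}+O(e^{-c/t})\,,\qquad S(Q):=\sum_p\frac{\pi^2-\te_p^2}{\te_p}\,,
\end{equation}
where, throughout, $\ep=-1$ for Dirichlet and $\ep=1$ for Neumann conditions. The argument of~\cite{EGS} uses only these three coefficients, and its authors observe that it fails without convexity because of thin spikes. We therefore need a new invariant that detects small features.

A \emph{chord} of~$Q$ is a side, or a segment through the interior of~$Q$ each of whose ends is either a vertex or an interior point of a side that it meets orthogonally. A chord that is not a side is called a \emph{diagonal}, an \emph{altitude} or a \emph{rung} according as two, one or none of its ends are vertices. Let $d(Q)$ be the length of the shortest chord.

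\begin{theorem}\label{T.d}
If two polygons $P$ and $Q$ are Dirichlet or Neumann isospectral, then $d(P)=d(Q)$. In particular, $Q$ has at most $|\pd P|/d(P)$ sides.
\end{theorem}

For a regular $n$-gon with $n\geq4$ this bound equals~$n$, and the isoperimetric inequality for polygons finishes the proof. Except in acute triangles, $2d$ is the length of the shortest closed billiard orbit. M\aa rdby and Rowlett~\cite{MR} conjectured that the length of the shortest closed geodesic is a spectral invariant of convex polygons. Our theorems prove this for all polygons, provided that orbits through vertices are counted.

The difficulty in Theorem~\ref{T.d} is cancellation. The leading wave trace singularities of diffractive orbits are known~\cite{BPS,Hillairet,FHH}, and were used for inverse problems in~\cite{Durso,HLR}. However, their coefficients have both signs, and an unknown polygon may have many shortest orbits. We compute instead the exact contribution of each orbit. For a chord it is an analytic function of time after the period, and we continue it through the complex plane back to time zero. There it blows up, with a coefficient whose sign does not depend on the angles, so no cancellation can occur. Semi-regular polygons that are not regular require the same analysis for the second shortest chord.

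The multiple scattering series that we start from generalizes Sommerfeld's formula for a wedge. It is due to \v S\v tov\'\i\v cek~\cite{Stovicek} and Hannay and Thain~\cite{HT}, and Giraud~\cite{Giraud} applied it to isospectral billiards. We prove the version that we need. The universal pole behind the blow-up is known in physics as the kinematic pole of a form factor (see e.g.~\cite{CDF}).

The trace formula is proved in Section~\ref{S.trace}, and cancellation is ruled out in Section~\ref{S.chords}. Section~\ref{S.polygons} proves Theorem~\ref{T.main} when the unknown domain is a polygon. Section~\ref{S.reduction} reduces the general case to that one.

\section{An exact trace formula for polygons}
\label{S.trace}

Let $G_Q$ be the kernel of $(m^2-\Delta)^{-1}$ on a polygon~$Q$. In this section we expand
\[
R_Q(m):=\int_Q\lim_{y\to x}\Big(G_Q(x,y)-\frac1{2\pi}K_0(m|x-y|)\Big)\,dx
\]
as $m\to\infty$. The spectrum determines $R_Q$ up to an additive constant, because
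\[
R_Q(m)-R_Q(1)=\sum_k\Big(\frac1{\lambda_k+m^2}-\frac1{\lambda_k+1}\Big)+\frac{|Q|}{2\pi}\log m\,.
\]

Let $X$ be the double of~$Q$, an oriented flat surface with a cone point of angle $2\te_p$ at each vertex~$p$. Let $\iota$ exchange its two sheets. If $G$ is the resolvent kernel of the Friedrichs Laplacian on~$X$, then $G_Q(x,y)=G(x,y)+\ep G(x,\iota y)$. Put $\nu_p:=\pi/\te_p>\frac12$ and
\begin{equation}\label{D}
D_p(z):=\frac{\nu_p}{2\pi}\,\frac{\sin\pi\nu_p}{\cos\pi\nu_p-\cos\nu_pz}\,.
\end{equation}
The vertex is \emph{diffractive} if $\nu_p$ is not an integer; otherwise $D_p=0$. In the diffractive case $D_p$ decays like $e^{-\nu_p|\operatorname{Im}z|}$, and its poles are the points $z\equiv\pm\pi$, with residues $\pm\frac1{2\pi}$. Here $\equiv$ is congruence modulo~$2\te_p$. For real~$\psi$ define a distribution in $u\in\RR$ by
\[
\cD_{p,\psi}(u):=\operatorname{p.v.}D_p(\psi+iu)+\tfrac12\big(1_{\psi\equiv\pi}+1_{\psi\equiv-\pi}\big)\delta(u)\,.
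\]
For every vertex, the Plemelj formulas give
\begin{equation}\label{plemelj}
\lim_{\eta\downarrow0}\cD_{p,\psi\mp\eta}=\cD_{p,\psi}-1_{\psi\equiv\pm\pi}\,\delta\,.
\end{equation}
The angle~$\psi$ of a broken geodesic at a cone point is measured counterclockwise from the incoming leg to the outgoing one, both seen as rays from that point.

Let $\tau\in\{\id,\iota\}$. A \emph{closed $\tau$-geodesic} with $k\geq1$ vertices is a sequence $c=(\sigma_1,\dots,\sigma_k)$ of oriented saddle connections such that $\sigma_j$ ends at the cone point~$p_j$ where $\sigma_{j+1}$ starts, with $\sigma_{k+1}:=\tau\sigma_1$. Its length is $|c|:=\sum_j|\sigma_j|$. If $\psi_j$ are its angles, we set
\begin{equation}\label{Ic}
I_c(m):=\frac1k\int_{\RR^k}e^{-m\sum_j|\sigma_j|\cosh s_j}\prod_{j=1}^k\cD_{p_j,\psi_j}(s_{j+1}-s_j)\,ds\,,
\end{equation}
where $s_{k+1}:=s_1$ if $\tau=\id$ and $s_{k+1}:=-s_1$ if $\tau=\iota$. The singular factors depend on independent linear forms, so their product makes sense, unless $\tau=\id$ and $\psi_j\equiv\pm\pi$ for all~$j$. In that case we call $c$ \emph{degenerate}. The product is then a distribution in the differences $s_{j+1}-s_j$ that is defined away from the origin, and we extend it across the origin in any way (by any constant if $k=1$). Two extensions change $I_c$ by a \emph{Bessel term}, by which we mean a finite linear combination of the functions $m^jK_0^{(j)}(m|c|)$, $j\geq0$.

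There are also closed $\tau$-geodesics without vertices: straight paths from $\tau x$ to~$x$ whose initial and final directions correspond under~$\tau$. For $\tau=\id$ they fill cylinders, and we set $I_c:=0$. For $\tau=\iota$ they are isolated, and $I_c$ will be a positive multiple of $e^{-m|c|}$. For $a>0$ we write
\[
F_a^Q:=\frac12\sum_{\tau=\id,\;|c|=2a}I_c+\frac\ep2\sum_{\tau=\iota,\;|c|=2a}I_c+B_a\,,
\]
where $B_a$ is a Bessel term with $|c|=2a$.

\begin{theorem}\label{T.trace}
One can choose the terms~$B_a$, with $B_a=0$ unless a cylinder or a degenerate geodesic has length~$2a$, and a constant~$C_Q$ so that the following holds. For every $b>0$ there is $\eta>0$ such that
\[
R_Q(m)=\ep\frac{|\pd Q|}{8m}+\frac{C_Q}{m^2}-\frac1{2m}\sum_{a\leq b}\pd_mF^Q_a(m)+O(e^{-(2b+\eta)m})\,.
\]
\end{theorem}

The proof uses sums over paths. A \emph{path}~$\ga$ from a regular point~$y$ to a regular point~$x$ of~$X$ consists of $k+1\geq1$ straight legs, with no cone points in their interiors, that meet at cone points $p_1,\dots,p_k$ with angles $\psi_1,\dots,\psi_k$. Let $\ell_0,\dots,\ell_k$ be the lengths of the legs and $|\ga|$ their sum. Unfolding shows that paths of bounded length fall into finitely many families, each defined by finitely many algebraic conditions on~$(x,y)$. Put $u_j:=s_j-s_{j-1}$ and
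\[
A_\ga(u):=\prod_{j=1}^k\cD_{p_j,\psi_j}(u_j)\,,\qquad
G_\ga[w]:=\frac1{4\pi}\int_{\RR^{k+1}}w\,e^{-m\sum_j\ell_j\cosh s_j}A_\ga(u)\,ds\,.
\]
We write $G_\ga:=G_\ga[1]$. For $k=0$ this is $\frac1{2\pi}K_0(m|\ga|)$.

If we move the endpoints slightly, $\ga$ is replaced by one or several nearby paths~$\ga'$. These may omit some initial and final vertices of~$\ga$ at which $\psi_j\equiv\pm\pi$. We give an omitted vertex the angle $\psi'_j:=\psi_j$ and the factor $\delta(u_j)$ in~$A_{\ga'}$, which does not change~$G_{\ga'}$.

\begin{lemma}\label{L.cont}
As the endpoints tend to those of~$\ga$, the sum $\sum_{\ga'}A_{\ga'}$ tends to $A_\ga$ in the sense of distributions.
\end{lemma}

\begin{proof}
First keep $y$ fixed and move $x$ to the right of the last leg. Let $j\geq0$ be the least index such that $\psi_i\equiv\pi$ for all $i>j$. There is one nearby path with last vertex~$p_i$ for each $j\leq i\leq k$, where $p_0:=y$. Write $\cD_i$ for the factors of~$A_\ga$. By~\eqref{plemelj}, the sum tends to
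\[
\cD_1\cdots\cD_j\,\delta\cdots\delta+\sum_{i>j}\cD_1\cdots\cD_{i-1}(\cD_i-\delta)\,\delta\cdots\delta=\cD_1\cdots\cD_k\,.
\]
The same argument applies on the left, and with the roles of $x$ and~$y$ exchanged.

Now let $\Phi$ be entire and bounded on vertical tubes, and consider $\sum_{\ga'}\int A_{\ga'}(u)\Phi(\psi'+iu)\,du$. For fixed~$y$, Cauchy's theorem shows that it is locally constant in~$x$ off finitely many rays. It is continuous at these rays by the previous paragraph, applied to each~$\ga'$. So it does not depend on~$x$, nor, by symmetry, on~$y$. Since $\psi'\to\psi$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.trace}]
\emph{Step 1: the resolvent kernel.} Let $\omega(\zeta):=(\cos\zeta,\sin\zeta)$, let $\vartheta$ be the direction of the last leg of~$\ga$ in a flat chart at~$x$, and put $\zeta:=\vartheta+is_k$. Then $\ell_k\cosh s_k=(x-p_k)\cdot\omega(\zeta)$, and the integrand depends on $(\vartheta,s_k)$ only through~$\zeta$. By Cauchy's theorem we may keep the contour of~$\zeta$ fixed when we differentiate in~$x$. Hence
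\[
\nabla_xG_\ga=G_\ga[-m\omega(\zeta)]\,,\qquad (m^2-\Delta_x)G_\ga=0\,.
\]
By shifting the contours a small fixed amount we can keep each factor $D_{p_j}$ away from its poles, and so bound it by $Ce^{-\nu_{p_j}|u_j|}$. (Factors equal to~$\delta$ are integrated out.) Since $\nu_{p_j}>\frac12$, for each $\eta>0$ we get
\begin{equation}\label{bound}
|G_\ga|+\ell_k^{1/2}|\nabla_xG_\ga|\leq C_\eta e^{-(|\ga|-\eta)m}\qquad(m\geq1)\,,
\end{equation}
uniformly for $|\ga|$ in a compact subset of $(0,\infty)$. For short paths, $G_\ga=O(1+|\log|\ga||)$.

Fix $T>2b+1$ and a smooth function~$\chi$ equal to~$1$ on $[0,T]$ and to~$0$ on $[T+1,\infty)$. Let $\widetilde G(x,y):=\sum_\ga\chi(|\ga|)G_\ga$. By Lemma~\ref{L.cont}, $\widetilde G(\cdot,y)$ is $C^1$ away from~$y$ and the cone points. By~\eqref{bound}, it is bounded and in~$H^1$ near the cone points. Therefore $(m^2-\Delta_x)\widetilde G=\delta_y+E$, where $E$ collects the terms in which $\chi$ is differentiated. We have $|E|\leq Ce^{-(T-1)m}/r$, where $r$ is the distance to the cone points. Since $0<G\leq C(1+|\log\operatorname{dist}(x,y)|)$ for $m\geq1$, it follows that $\widetilde G-G=O(e^{-(T-1)m})$ uniformly. It remains to integrate $\widetilde G(x,\tau x)$ over~$X$ for $\tau=\id$ and $\tau=\iota$, leaving out the trivial path.

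\smallskip
\emph{Step 2: the integrand is a divergence.} Let $\ga$ go from $\tau x$ to~$x$, and let $\vartheta'$ be the direction at~$x$ of the image under~$\tau$ of its first leg. Put $\zeta':=\vartheta'+is_0$ if $\tau=\id$ and $\zeta':=\vartheta'-is_0$ if $\tau=\iota$. Differentiation in~$x$ now inserts the factor $-m\xi$, where $\xi:=\omega(\zeta)-\omega(\zeta')$. Hence $G_\ga=\operatorname{div}V_\ga$ with
\[
V_\ga:=G_\ga[w]\,,\qquad w:=-\frac{\xi}{m\,\xi\cdot\xi}=-\frac{\omega\big(\frac{\zeta+\zeta'+\pi}2\big)}{2m\sin\frac{\zeta-\zeta'}2}\,.
\]
This requires $\vartheta\neq\vartheta'$, that is, that $\ga$ is not a closed $\tau$-geodesic through~$x$. We set aside the paths that fill cylinders. They contribute multiples of $K_0(m|c|)$, which are accounted for by Bessel terms. The other closed geodesics occupy finitely many segments.

The bound~\eqref{bound} also holds for~$|V_\ga|$. Indeed, away from its pole $|w|\leq Ce^{(|s_0|+|s_k|)/2}$, and this is absorbed because $\nu_{p_j}>\frac12$. To see that the contours can avoid the new pole too, let $v:=\operatorname{Im}(\zeta-\zeta')$. If $\tau=\iota$, the forms $u_1,\dots,u_k,v$ are independent and can be shifted separately. If $\tau=\id$, then $v=\sum u_j$, and $\vartheta-\vartheta'-\sum\psi_j$ takes finitely many values. So there are two cases. In the first, one of the $k+1$ factors is far from its poles, and the other $k$ can be shifted separately. In the second, $\vartheta-\vartheta'$ is the sum of the deviations of the $\psi_j$ from the nearest poles. We then give a dominant shift to an angle whose deviation has the sign of $\vartheta-\vartheta'$.

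\smallskip
\emph{Step 3: the fluxes.} Remove from~$X$ the disks of radius~$r$ about the cone points, and cut the rest along finitely many analytic arcs into cells on which the set of paths does not change. Apply the divergence theorem to $\sum_\ga\chi(|\ga|)V_\ga$ on each cell. The terms in which $\chi$ is differentiated are $O(e^{-(T-1)m})$. At a point of an arc, group the paths from either side according to their limit. If the limit is neither trivial nor closed, the two fluxes cancel by Lemma~\ref{L.cont}. Three contributions remain.

(i) The short straight path from $\iota x$ to~$x$ across a side becomes trivial on~$\pd Q$. For it $w=-\omega(\vartheta)/(2m\cosh s_0)$, so its outward flux is $\frac1{8m}$ per unit length on each sheet. This gives the term $\ep|\pd Q|/8m$.

(ii) On the circles of radius~$r$, the paths that are present in the exact cones have total flux $m^{-2}\Psi(mr)$ for some function~$\Psi$, by scaling. The other paths have flux $O(r)$. All the remaining terms in the identity converge as $r\to0$, so $\Psi$ has a limit at~$0$. This gives $C_Q/m^2$.

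(iii) Suppose that the limit~$\ga$ is closed. For the nearby paths, $\vartheta-\vartheta'$ is positive when $x$ is on the left of~$\ga$ and negative when it is on the right. In the sense of distributions,
\[
\frac1{2\sin\frac{+0+iv}2}-\frac1{2\sin\frac{-0+iv}2}=2\pi\delta(v)\,.
\]
If the geodesic is not degenerate, then $v$ and the arguments of the singular factors of~$A_\ga$ are independent. All products are then tensor products, and Lemma~\ref{L.cont} allows us to pass to the limit. The net flux per unit length is
\begin{equation}\label{jump}
\frac1{2m}\int\cosh s_k\;\delta(v)\,e^{-m\sum_j\ell_j\cosh s_j}A_\ga(u)\,ds\,.
\end{equation}
For $k=0$ this is $e^{-m|c|}/4m$. For $k\geq1$, integration along the saddle connection through~$x$ multiplies~\eqref{jump} by its length $\ell_0+\ell_k$. Averaging over the shifts $(\sigma_1,\dots,\sigma_k)\mapsto(\sigma_2,\dots,\sigma_k,\tau\sigma_1)$, which preserve~$I_c$, we obtain $-\frac1{2m}\pd_mI_c$ for each~$c$.

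In the degenerate case the one-sided limits of $A_{\ga'}/\sin\frac{\zeta-\zeta'}2$ still exist as distributions in~$u$. Indeed, they are boundary values of holomorphic functions of polynomial growth in tubes over convex cones~\cite[Theorem 3.1.15]{Hormander}. Near any $u\neq0$ one factor of~$A_\ga$ is smooth, so the previous argument applies there. Hence~\eqref{jump} holds up to a distribution supported at $u=0$. Integrating over the common translation of the~$s_j$ produces a smooth function of~$u$ times $m^{-1}K_1(mL)$, where $L^2=\sum_{i,j}\ell_i\ell_j\cosh(s_i-s_j)$. The discrepancy is therefore a combination of the functions
\[
\pd_L^j\big(Lm^{-1}K_1(mL)\big)=-m^{-1}\pd_m\pd_L^jK_0(mL)
\]
at $L=|c|$, and it is accounted for by a Bessel term.

Finally, closed geodesics longer than~$2b$ go into the remainder, because the set of lengths is discrete.
\end{proof}

\section{Chords as spectral invariants}
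\label{S.chords}

We now show that the contributions of chords cannot cancel. An \emph{orbit} is the projection to~$\overline Q$ of a closed $\tau$-geodesic. It is a closed polygonal curve that obeys the law of reflection on the sides and may leave a vertex in any direction. A \emph{chord orbit} runs once back and forth along a chord.

\begin{defi}
A chord length~$a$ of~$Q$ is \emph{good} if all orbits of length~$2a$ are chord orbits and all vertices at the ends of chords of length~$a$ are diffractive, except that a side may end at a right angle.
\end{defi}

For fixed~$a$ let $f_p(u):=D_p(iu)$ and
\begin{align*}
J[f]&:=\int_\RR f(2s)\,e^{-2am\cosh s}\,ds\,,\\
J[f,g]&:=\int_{\RR^2}f(2s)\,g(2s')\,e^{-2am\cosh s\cosh s'}\,ds\,ds'\,.
\end{align*}
Only the even parts of $f$ and~$g$ matter. A function of~$m$ is \emph{elementary} if it is a Bessel term plus a multiple of~$e^{-2am}$.

A side lifts to one saddle connection, a diagonal to two, and an altitude to a loop of twice its length. So the angles in~\eqref{Ic} are $0$ or $\pm2\phi_p$, where $\phi_p$ is the angle between the chord and one of the sides at its end~$p$. Using the variables $\frac12(s_1\mp s_2)$ when $k=2$, we find the following contributions to~$F_a^Q$. A side with diffractive ends $p,q$ gives
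\begin{equation}\label{side}
J[f_pf_q,1]+\ep J[f_p,f_q]\,.
\end{equation}
A diagonal with diffractive ends gives
\begin{equation}\label{diag}
2J[f_pf_q+h,1]+2\ep J[f_p,\cD_{q,2\phi_q}]+2\ep J[f_q,\cD_{p,2\phi_p}]\,,
\end{equation}
where $h(u)=\cD_{p,2\phi_p}(u)\,\cD_{q,2\phi_q}(\pm u)$ and the sign depends on the choice of sides. An altitude from a diffractive vertex~$p$ gives
\begin{equation}\label{alt}
D_p(2\phi_p)J[1]+\ep J[f_p]\,,
\end{equation}
with a Bessel term in place of the first summand if $2\phi_p\equiv\pm\pi$. A side from a diffractive vertex~$p$ to a right angle gives one half of~\eqref{alt}, with $\phi_p=0$. A side between two right angles gives $\frac\ep4e^{-2am}$ plus a Bessel term. Rungs give Bessel terms.

\begin{proposition}\label{P.count}
Let $a$ be a good length of~$Q$. Then $F_a^Q(m)=\int e^{-2amx}\rho(x)\,dx$, where $\rho$ is a tempered distribution supported in $[1,\infty)$ and analytic on $(1,\infty)$. The function $F_a^Q$ determines two numbers $N_1$ and $N_2$, which vanish if it is elementary. They are sums over the chords of length~$a$:
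\begin{itemize}
\item $N_2$ receives $1$ from each side with diffractive ends and at least~$2$ from each diagonal;
\item $N_1$ receives $1$ from each altitude, $\frac12$ from each side with exactly one right angle, and $\frac12$ from each end~$p$ of a diagonal with $2\phi_p\equiv\pm\pi$.
\end{itemize}
Suppose moreover that $a<2d(Q)$ and that $Q$ is not a rectangle. If $N_1=0$, then all chords of length~$a$ are sides or diagonals with diffractive ends. In particular $N_1+N_2>0$, so $F_a^Q$ is not elementary and is not zero.
\end{proposition}

\begin{proof}
We first remove the singularities at $u=0$. The even part of $\cD_{p,\psi}$ is an analytic function plus a multiple of~$\delta$, and $J[f,\delta]=\frac12J[f]$. Up to a distribution supported at~$0$, which gives a Bessel term, the even part of $h(2s)$ is an analytic function plus a multiple of the finite part of $\cosh s/\sinh^2s$. The latter gives an elementary term, because
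\[
\operatorname{f.p.}\int_\RR\frac{\cosh s}{\sinh^2s}K_0(z\cosh s)\,ds=-z\int_\RR K_1(z\cosh s)\,ds=-\pi e^{-z}\,.
\]

For each of the remaining even analytic functions~$f$, put $\tilde f(y):=f(2\arccosh y)$. Since the poles of~$D_p$ are real, $\tilde f$ is holomorphic near $[1,\infty)$ and in the upper half-plane, and it extends meromorphically to $y=0$. The density~$\rho$ of $J[f]$ is $2\tilde f(x)/\sqrt{x^2-1}$. That of $J[f,g]$ is
\begin{equation}\label{conv}
4\int_1^x\frac{\tilde f(y)\,\tilde g(x/y)\,dy}{\sqrt{(y^2-1)(x^2-y^2)}}=4\int_0^1\frac{\tilde f(x^t)\,\tilde g(x^{1-t})\log x\,dt}{\sqrt{(x^{2t}-1)(x^{2-2t}-1)}}\,,
\end{equation}
which is holomorphic near $[1,\infty)$ and in the upper half-plane. On $(1,\infty)$, the density of an elementary function is $(x^2-1)^{-1/2}$ times a polynomial in $(x^2-1)^{-1}$. Hence
\begin{equation}\label{UW}
\rho(x)=U(x)+\frac{W(x)}{\sqrt{x^2-1}}\qquad(x>1)\,,
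\end{equation}
where $U$ is a sum of terms~\eqref{conv} and $W$ is meromorphic at $x=1$. Continuation around $x=1$ shows that $\rho$ determines both $U$ and~$W$.

The key fact is that $y=0$ corresponds to the pole of~$D_p$ at~$-\pi$, whose residue does not depend on the angle. For every diffractive vertex,
\begin{equation}\label{pole}
\tilde f_p(y)=-\frac1{4\pi y}+O(1)\qquad(y\to0)\,.
\end{equation}
If $\psi\not\equiv0$, then $D_p(\psi\pm2i\arccosh y)$ is either bounded near $y=0$ or equal to $\frac1{4\pi y}+O(1)$. As $2\phi_p\not\equiv0$ for a diagonal, the coefficient of~$y^{-2}$ in~$\tilde h$ is nonnegative.

Let $x=ir$ with $r\downarrow0$. Deform the path in~\eqref{conv} into the circular arc from $1$ to $e^{i\pi/4}$, the segment to $re^{i\pi/4}$ and the circular arc to~$ir$. If $\tilde f$ and $\tilde g$ have at most simple poles at~$0$, this shows that~\eqref{conv} is $O(r^{-1}|\log r|)$. If $\tilde f=y^{-2}$ and $\tilde g=1$, the substitution $x^2/y^2=\cos^2t+x^2\sin^2t$ turns~\eqref{conv} into
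\[
\frac4{x^2}\int_0^{\pi/2}\sqrt{\cos^2t+x^2\sin^2t}\,dt=\frac{4+o(1)}{x^2}\,.
\]
By \eqref{side}--\eqref{alt} and~\eqref{pole}, the limits
\[
N_2:=\lim4\pi^2x^2U(x)\,,\qquad N_1:=-2\pi\ep\lim xW(x)
\]
have the stated values.

For the last claim, note that a side with two right angles has rungs next to it. Slide a rung of length~$a$ in both directions until it meets a vertex. As $a<2d(Q)$, each of the two limiting segments is a single chord. It is a side with two right angles, an altitude, or a diagonal orthogonal to a side. The last two kinds contribute to~$N_1$. So if $N_1=0$, both are sides and $Q$ is a rectangle.
\end{proof}

\begin{lemma}\label{L.compare}
Let $P$ and $Q$ be isospectral polygons with $F^P_b=F^Q_b$ for all $b<a$. Suppose that, for each of them, either $a$ is a good length or $F_a$ is elementary (possibly zero). Then $F_a^P=F_a^Q$.
\end{lemma}

\begin{proof}
Theorem~\ref{T.trace} gives $F_a^P-F_a^Q=O(e^{-(2a+\eta)m})$. By the support theorem for Laplace transforms, the two densities agree as distributions near $x=1$. They are analytic on $(1,\infty)$, so they agree everywhere.
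\end{proof}

From now on, distances and angles are measured inside the polygon. We write $d:=d(Q)$ and call the chords of length~$d$ \emph{minimal}. A shortest path from a side or a vertex to a disjoint side is a concatenation of chords. So its length is at least~$d$, and it is a single chord if its length is less than~$2d$.

We also note that
\begin{equation}\label{wedge}
\text{no orbit meets only one side, or only two adjacent sides.}
\end{equation}
Otherwise, let $o$ be a vertex common to these sides. Away from~$o$, the function $|z-o|^2$ would be strictly convex along the orbit, even across reflections, and it could not attain its maximum.

\begin{lemma}\label{L.min}
Let $Q$ be a polygon other than a triangle.
\begin{enumerate}
\item[(i)] Every orbit of length at most~$2d$ is a chord orbit.
\item[(ii)] A minimal side or diagonal makes angles of at least $\pi/2$ with the other sides at its ends.
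\item[(iii)] A minimal altitude from~$p$ makes an acute angle with at most one side~$e$ at~$p$. If it does, it cuts off from~$Q$ a right triangle with hypotenuse~$e$.
\end{enumerate}
In particular, $d$ is a good length.
\end{lemma}

\begin{proof}
(i) If the orbit meets two disjoint sides, its two arcs between them are chords with the same ends, and we are done. Otherwise, by~\eqref{wedge}, the sides that it meets form a triangular component of~$\pd Q$. If this component bounds a hole, the orbit can only run along its sides, and the claim is clear. Suppose that it is the outer boundary. A point of the orbit is within distance~$d$ of all three sides, so the inradius of the triangle is at most~$d$. But $Q$ has a hole, and the distance from the holes to the outer boundary is less than the inradius. This is a contradiction.

(ii) If the chord made an acute angle with a side at one end, its other end would be at distance less than~$d$ from that side.

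(iii) Let $e'$ be the side containing the foot. If the angle with~$e$ is acute, then $e$ is at distance less than~$d$ from~$e'$, so these sides meet. The resulting right triangle contains no hole, since a hole would also be too close to~$e'$. If this happened with both sides at~$p$, then $Q$ would be a triangle.

The last assertion follows because angles larger than $\pi/2$ are diffractive.
\end{proof}

\begin{corollary}\label{C.d}
If $P$ and $Q$ are isospectral polygons and neither is a triangle, then $d(P)=d(Q)=d$ and $F^P_d=F^Q_d$.
\end{corollary}

\begin{proof}
By Lemma~\ref{L.min}, $F_a^Q=0$ for $a<d(Q)$. If $Q$ is not a rectangle, then $F^Q_{d(Q)}\neq0$ by Proposition~\ref{P.count}. If it is a rectangle, this function is a Bessel term plus a nonzero multiple of $e^{-2d(Q)m}$, so it is again nonzero. The same holds for~$P$. Now apply Lemma~\ref{L.compare} at $a=\min\{d(P),d(Q)\}$.
\end{proof}

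\section{Spectral determination among polygons}
\label{S.polygons}

This section is devoted to the following result. Together with Corollary~\ref{C.d}, it also proves Theorem~\ref{T.d}.

\begin{theorem}\label{T.polygons}
Let $P$ be as in Theorem~\ref{T.main}. Any polygon~$Q$ that is Dirichlet or Neumann isospectral to~$P$ is congruent to it.
\end{theorem}

By~\eqref{heat}, $P$ and $Q$ have the same area, perimeter and value of~$S$. For a simply connected polygon,
\[
S=4\pi+\sum_pH(\te_p)\,,\qquad H(\te):=\frac{(\pi-\te)^2}\te\,.
\]
The function $H$ is nonnegative and convex, and it decreases on $(0,\pi]$. We write $D_\Theta$ and $f_\Theta$ for the functions attached to a vertex of angle~$\Theta$. If $\pi/2<\Theta<\pi$, then~\eqref{D} shows that
\begin{equation}\label{sign}
D_\Theta\text{ is positive and increasing on }[0,2\Theta-\pi)\text{, and negative on }(2\Theta-\pi,\pi)\,.
\end{equation}
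We need three lemmas. The first identifies minimal altitudes, and the other two control the second shortest orbit.

\begin{lemma}\label{L.alt}
Suppose that $Q$ is not a triangle and that $F_d^Q=cJ[1]+\ep\mu J[f_\Theta]$, with $\mu>0$ and $\pi/2<\Theta<\pi$. Then one of the following holds.
\begin{enumerate}
\item[(i)] $Q$ is a convex quadrilateral. If $\mu=1$, its angles are $\frac\pi2,\frac\pi2,\Theta,\pi-\Theta$.
\item[(ii)] Each minimal chord~$\sigma$ starts at a vertex of angle~$\Theta$. It is either a side ending at a right angle (we then set $\mu_\sigma:=\frac12$ and $\phi_\sigma:=0$) or an altitude making an angle $\phi_\sigma<\Theta-\frac\pi2$ with a side (we then set $\mu_\sigma:=1$). Moreover,
\begin{equation}\label{weights}
\sum_\sigma\mu_\sigma=\mu\,,\qquad\sum_\sigma\mu_\sigma D_\Theta(2\phi_\sigma)=c\,.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Since $N_2=0$, there are no contributions of the form \eqref{side} or~\eqref{diag}. Comparing the functions~$W$ in~\eqref{UW}, we see that $\sum\mu_\sigma\tilde f_{p_\sigma}-\mu\tilde f_\Theta$ is a polynomial in $(x^2-1)^{-1}$. Here the sum runs over the minimal chords with exactly one diffractive end~$p_\sigma$. This function is regular at~$1$ and tends to zero at infinity, so it vanishes. Each $\tilde f_p$ is asymptotic to a nonzero multiple of $x^{-2\nu_p}$, so different angles give linearly independent functions. Hence all the $p_\sigma$ have angle~$\Theta$, and $\sum\mu_\sigma=\mu$. By Lemma~\ref{L.min}, each minimal altitude has $\phi_\sigma\leq\Theta-\frac\pi2$ and cuts off a right triangle.

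If there is a minimal rung, slide it as in the proof of Proposition~\ref{P.count}. This shows that $Q$ is a rectangle with a right triangle attached to one side, or to each of two opposite sides, which gives~(i). If there is none, then $\phi_\sigma\neq\Theta-\frac\pi2$ and no minimal side has two right angles. So no geodesic of length~$2d$ is degenerate, and~\eqref{alt} gives~(ii).
\end{proof}

\begin{lemma}\label{L.three}
Let $e=[p,o]$ be a side of a simply connected polygon whose neighbors $e_-\ni p$ and $e_+\ni o$ are disjoint. Assume that $\te_p>\pi/2$ and $\te_p+\te_o>\pi$. Consider an orbit that meets~$e_-$ and meets no sides other than $e_-,e,e_+$.
\begin{enumerate}
\item[(i)] If $\te_o\geq\pi/2$, the orbit is contained in~$e$.
\item[(ii)] Suppose that an altitude~$\sigma$ from $p$ to~$e_+$ cuts off a right triangle with hypotenuse~$e$. Then the orbit is the chord orbit of $\sigma$ or of~$e$, or it is longer than $2\sqrt2\,|\sigma|$.
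\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma$ be $e$ in case~(i) and the closed triangle in case~(ii). The closed polygon is a $\mathrm{CAT}(0)$ space and $\Sigma$ is convex, so the distance~$\Phi$ to~$\Sigma$ is convex on segments. Near an interior point of~$e_-$ we have $\Phi(z)=|z-p|$, because $e_-$ makes an angle larger than $\pi/2$ with~$\Sigma$. Near an interior point of~$e_+$ outside~$\Sigma$, the function $\Phi$ is $|z-o|$ if $\te_o>\pi/2$, and a linear coordinate along~$e_+$ otherwise. In all cases its normal derivative vanishes. Thus, where it is positive, $\Phi$ is convex along the orbit, even across reflections. If its maximum were positive, it would be constant on the orbit, which is impossible near~$e_-$. So the orbit lies in~$\Sigma$, and (i) follows.

In case (ii) the orbit passes through~$p$. Unfold the wedge at~$o$. An arc between consecutive visits to~$p$ either runs along~$e$ and back, or has length $2|e|\sin j\te_o$ for an integer $j\geq1$ with $j\te_o<\pi/2$. The case $j=1$ is the orbit of~$\sigma$. If $j\geq2$, then $\te_o<\pi/4$ and the length is at least $4|\sigma|\cos\te_o>2\sqrt2\,|\sigma|$. Two or more arcs have total length at least~$4|\sigma|$.
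\end{proof}

\begin{lemma}\label{L.second}
Let $Q$ be simply connected with at least six sides, and let $a$ be its least chord length larger than~$d$. Assume that either
\begin{enumerate}
\item[(A)] $a<2d$, and the minimal chords are two sides whose angles all exceed~$\pi/2$; or
\item[(B)] $a<2d/\sqrt3$, and the minimal chords are as in Lemma~\ref{L.alt}(ii).
\end{enumerate}
Then any polygon~$P$ isospectral to~$Q$, other than a triangle, has an orbit with length in $(2d,2a]$.
\end{lemma}

\begin{proof}
Each minimal chord joins the two neighbors of a side to which Lemma~\ref{L.three} applies. Call such sides \emph{special}. As $a<2d$, any two disjoint sides at distance less than~$a$ are the neighbors of a special side.

We first show that an orbit of~$Q$ of length at most~$2a$ is a chord orbit. By~\eqref{wedge} it meets two disjoint sides. If it meets two at distance~$a$, both arcs between them are the same chord. Otherwise, any two disjoint sides that it meets are neighbors of a special side. As there are at least six sides, either the orbit meets only a special side and its neighbors, or it meets three alternate sides of a hexagon. The second possibility requires three special sides, contrary to~(A), and length at least~$3d$, contrary to~(B). In the first, the claim follows from Lemma~\ref{L.three}.

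Next we show that $a$ is good. Suppose that a chord~$\sigma$ of length~$a$ ends at a vertex~$q$ of angle $\pi/k$, $k\geq2$, where $k\geq3$ if $\sigma$ is a side.

If $\sigma$ is an altitude with foot on~$e'$, both sides at~$q$ are at distance less than~$a$ from~$e'$. As there are at least six sides, one of them is adjacent to~$e'$ and is special. But its angle with~$e'$ is acute and its other angle is $\pi/k$, whereas a special side has an angle larger than~$\pi/2$.

If $\sigma$ joins $q$ to a vertex~$p$, some side $e\neq\sigma$ at~$q$ makes an angle of at most $\pi/3$ with~$\sigma$. The shortest path from $p$ to~$e$ is shorter than~$a$, so it is a minimal chord~$[p,p']$. If $p'$ is interior to~$e$, we are in case~(B) and $d\leq a\sin\frac\pi3$, a contradiction. So $p'$ is the other end of~$e$, and $a^2\geq d^2+|e|^2$. Then $a\geq\sqrt2\,d$, contrary to~(B). Also $|e|<a$, so $e$ is a minimal side ending at~$q$, contrary to~(A).

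Thus $F^Q_b=0$ for $d<b<a$, and $F_a^Q\neq0$ by Proposition~\ref{P.count}. If $P$ had no orbit with length in $(2d,2a]$, Corollary~\ref{C.d} and Lemma~\ref{L.compare} would give $F_a^Q=F_a^P=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.polygons}]
Let $N$ be the number of sides of~$Q$.

\smallskip
\emph{Triangles.} Let $P$ be a triangle. A triangle is determined by its area, its perimeter and the sum of the reciprocals of its angles~\cite{GM}, so it suffices to show that $Q$ is a triangle. Suppose that it is not.

By~\eqref{wedge}, every orbit of~$P$ meets all three sides. By the solution of Fagnano's problem, the shortest orbit is unique. It is the orthic triangle if $P$ is acute, and the chord orbit of the altitude from the largest angle otherwise. Call its length~$2a$. If $P$ is acute or right, then $F_a^P$ is a nonzero multiple of~$e^{-2am}$; in the right case~\eqref{Ic} gives $F_a^P=\ep J[\delta]$. If $P$ has an obtuse angle~$\Theta$, then $F^P_a=cJ[1]+\ep J[f_\Theta]$. Here $c<0$ by~\eqref{sign}, because the altitude splits $\Theta$ into two acute angles. As in Corollary~\ref{C.d}, we get $d=a$ and $F_d^Q=F_a^P$.

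If $P$ is not obtuse, $Q$ is a rectangle by Proposition~\ref{P.count}. This is impossible, because $4H(\pi/2)<3H(\pi/3)$ implies $S(Q)<S(P)$. If $P$ is obtuse, \eqref{sign} and~\eqref{weights} exclude case~(ii) of Lemma~\ref{L.alt}. So $Q$ has angles $\frac\pi2,\frac\pi2,\Theta,\pi-\Theta$. Both acute angles of~$P$ are less than $\pi-\Theta$, and one is less than $\pi/4$. As $H(\pi/4)>2H(\pi/2)$, we again get $S(Q)<S(P)$.

In the remaining cases $Q$ is therefore not a triangle, and Corollary~\ref{C.d} applies.

\smallskip
\emph{Rectangles.} Here $F_d^Q=F_d^P$ is elementary, so $Q$ is a rectangle. Its area and perimeter determine it.

\smallskip
\emph{Semi-regular polygons: preliminaries.} Let $P$ be a semi-regular $n$-gon with $n\geq4$, other than a square, scaled to have inradius~$1$. It has $n-1$ exterior angles equal to some~$\alpha$ and one equal to $\beta\in(0,\alpha]$. It has $n-2$ sides of length $\ell:=2\tan\frac\alpha2$. The other two are adjacent and have length $b:=\tan\frac\alpha2+\tan\frac\beta2\in(\frac\ell2,\ell]$. We first find its short orbits.

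Let $n\geq5$, so that all angles are obtuse. The neighbors of a side~$e$ are then at distance~$|e|$. Any other two disjoint sides are at distance larger than~$\ell$. Indeed, such a pair exists only if $n\geq6$, so that $\alpha<2\pi/5$ and $\alpha+\frac\beta2\leq\frac\pi2$. If the pair is separated by exactly the two sides of length~$b$, their distance is the length $2\sin\frac{\alpha+\beta}2/\cos\frac\alpha2>\ell$ of the diagonal joining them. Otherwise, both boundary arcs between them subtend an angle of at least $3\alpha/2$ at the center, and their distance is at least $2\sin\frac{3\alpha}4>\ell$. Thus $d=b$. An orbit shorter than~$2\ell$ can only meet one side of length~$b$ and its neighbors. By Lemma~\ref{L.three},
\begin{equation}\label{short5}
\text{orbits of $P$ shorter than $2\ell$ are chord orbits of sides of length $b$}\quad(n\geq5).
\end{equation}

Let $n=4$. Then $P$ is a kite $ABCE$, with angle $\te\in(\frac\pi3,\frac\pi2)$ at $A,C,E$ and angle $\Theta:=2\pi-3\te$ at~$B$. The law of sines gives $\ell=b(1+2\cos\te)$. By~\eqref{wedge} and symmetry, we may assume that a given orbit meets $AB$ and~$CE$. If it also meets~$AE$, it touches all sides of the acute triangle bounded by these three lines. By Fagnano's theorem its length is then at least $2\ell\sin^2\te>2b$. Otherwise Lemma~\ref{L.three}(ii) applies with $e=BC$. Hence
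\begin{equation}\label{short4}
\text{orbits of $P$ shorter than $2b$ are those of the two altitudes from $B$}\quad(n=4).
\end{equation}
So $d=b\sin\te$ and $F_d^P=2D_\Theta(\pi-2\te)J[1]+2\ep J[f_\Theta]$.

In both cases $Q$ has no holes. Its outer boundary encloses an area larger than~$\pi$, so a hole would force $|\pd P|>2\pi+3d$. But with $x:=\alpha/2<\pi/3$ we have $d>\frac{\sqrt3}2\tan x$ and
\[
|\pd P|-2\pi\leq2\pi\Big(\frac1x-\cot x\Big)\tan x<2.4\tan x<3d\,.
\]

If $Q$ is convex, it is congruent to~$P$ by the theorem of~\cite{EGS} recalled in the Introduction. So we assume that $Q$ is not convex and look for a contradiction. By the convexity of the tangent,
\[
\frac{|\pd P|^2}{|P|}=4(n-1)\tan\frac\alpha2+4\tan\frac\beta2<4(n-1)\tan\frac\pi{n-1}\,.
\]
The right-hand side is the least isoperimetric quotient of a convex polygon with fewer than $n$ sides. Passing to the convex hull decreases the quotient, so the hull of~$Q$ has at least $n$ vertices. Hence $N\geq n+1$.

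\smallskip
\emph{Semi-regular polygons with $n\geq5$.} If $P$ is regular, then $N\leq|\pd P|/d=n$, a contradiction. Otherwise, by~\eqref{short5}, $F_d^Q=F_d^P$ is twice~\eqref{side} with $\nu_p,\nu_q\in(1,2)$. Thus $N_1=0$ and $N_2=2$. By Proposition~\ref{P.count} and Lemma~\ref{L.min}, the minimal chords of~$Q$ are either two sides or a single diagonal, and they make angles larger than $\pi/2$ with the other sides at their ends.

To exclude the diagonal we let $m\to0$. If $f(2s)=O(e^{-(2+\eta)|s|})$ for some $\eta>0$, then $J[f,1]=2\int f(2s)K_0(2dm\cosh s)\,ds$ has the form
\begin{equation}\label{smallm}
c_0\log m+c_1+c_2m+O(m^2|\log m|)\,.
\end{equation}
So does $J[f,g]$ when $g$ satisfies the same bound. Hence $F_d^P$ has the form~\eqref{smallm}. The ends $p,q$ of the diagonal are reflex, so $\nu_p,\nu_q\in(\frac12,1)$, and the first term of~\eqref{diag} also has this form. On the other hand,
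\[
f_p(2s)\leq-ce^{-2\nu_p|s|}\,,\qquad\operatorname{Re}D_q(2\phi_q+iu)>0\,,
\]
where $c>0$. The second inequality holds because $\cos2\nu_q\phi_q<\cos\pi\nu_q<0$. Put $Z:=2dm\cosh s\cosh s'$. Then $-J[f_p,\cD_{q,2\phi_q}]$ is an affine function of~$m$ plus
\[
\int_{\RR^2}|f_p(2s)|\operatorname{Re}D_q(2\phi_q+2is')\,(e^{-Z}-1+Z)\,ds\,ds'\,.
\]
This integral is $o(m)$, since $2\nu_p,2\nu_q>1$. The region where $|s'|\leq1$ and $m\cosh s\geq1$ shows that it is at least a positive multiple of~$m^{2\nu_p}$. The last term of~\eqref{diag} behaves in the same way, with the same sign. As $2\nu_p<2$, \eqref{diag} is not of the form~\eqref{smallm}.

So the minimal chords of~$Q$ are two sides. As $|\pd Q|=2d+(n-2)\ell$ and $N>n$, some side has length in $(d,\ell)$. Since $\ell<2d$, Lemma~\ref{L.second}(A) contradicts~\eqref{short5}.

\smallskip
\emph{Semi-regular polygons with $n=4$.} Since $Q$ is not convex, case~(ii) of Lemma~\ref{L.alt} holds with $\mu=2$. In particular, $Q$ has a vertex of angle~$\Theta$. The exterior angles at its other convex vertices add up to more than $3(\pi-\te)$. If there were at most three of them, Jensen's inequality would give $S(Q)>S(P)$. So $Q$ has at least five convex vertices. As $|\pd Q|<6b<7d$, it is a hexagon with exactly one reflex vertex.

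We have $b<2d/\sqrt3$. By Lemma~\ref{L.second}(B) and~\eqref{short4}, no chord of~$Q$ has length in $(d,b)$. As $|\pd Q|<6b$, some side is minimal. By~\eqref{weights} the number of minimal sides is two or four, and four is impossible because $D_\Theta(0)<D_\Theta(\pi-2\te)$. So there are two minimal sides and one minimal altitude. Then $2d+4b\leq|\pd Q|=4b(1+\cos\te)$, which means that $\te\leq\arctan2$.

At most two minimal chords start at any vertex, one for each adjacent side. Hence $Q$ has two angles equal to~$\Theta$, besides a right angle and a reflex angle. Its two other angles add up to less than $6\te-\frac{3\pi}2$. The identity $S(Q)=S(P)$ then gives
\[
H\Big(\frac\pi2\Big)+2H\Big(3\te-\frac{3\pi}4\Big)-3H(\te)<0\,.
\]
The left-hand side decreases on $[\frac\pi3,\arctan2]$, because $3\te-\frac{3\pi}4<\te$ there. At $\te=\arctan2$ it equals $11.38\ldots-11.21\ldots>0$. This is a contradiction.

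\smallskip
\emph{Nearly regular polygons.} Let $P$ be as in Theorem~\ref{T.main}(b), close to a regular $n$-gon~$P_0$ with unit sides. Then $N\leq|\pd P|/d(P)<n+1$. As above, the isoperimetric inequality shows that the hull of~$Q$ has at least $n$ vertices. So $Q$ is a convex $n$-gon. By compactness and the equality case of that inequality, $Q$ is also close to~$P_0$ after a rigid motion.

In~$P_0$, two points on disjoint sides are at distance at least~$1$, with equality only for the ends of a side. Hence there is $\eta>0$ such that, in any $n$-gon close enough to~$P_0$, an orbit shorter than $2+\eta$ meets only three consecutive sides. By Lemma~\ref{L.three} it is the chord orbit of a side. Lemma~\ref{L.compare} now gives $F_a^P=F_a^Q$ for all $2a<2+\eta$. Since $N_2$ counts the sides of length~$a$, the two polygons have the same side lengths, and each $F_a$ is a single term~\eqref{side}.

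This term determines the pair $\{\te_p,\te_q\}$. To see this, put $M_f(z):=\int f(2s)\cosh^{-z}s\,ds$. For $\operatorname{Re}z>0$,
\[
\frac{(2a)^z}{\Gamma(z)}\int_0^\infty F_a(m)\,m^{z-1}\,dm=M_{f_pf_q}(z)M_1(z)+\ep M_{f_p}(z)M_{f_q}(z)\,.
\]
Here $M_1(z)=\sqrt\pi\,\Gamma(\frac z2)/\Gamma(\frac{z+1}2)$. Since $1<\nu_p<2$, we have $f_p(2s)=c_p\cosh^{-2\nu_p}s+O(\cosh^{-4}s)$ with $c_p\neq0$, locally uniformly in the angle. So the first product continues holomorphically to the strip $-4<\operatorname{Re}z<-2$. In that strip $M_{f_p}$ has a single pole, which is simple and lies at~$-2\nu_p$, and it has no zeros in a neighborhood of the pole of locally uniform size. As $\nu_p$ and $\nu_q$ are close, the poles of the sum in the strip, counted with multiplicity, are exactly $-2\nu_p$ and~$-2\nu_q$.

Thus sides of equal length in $P$ and~$Q$ carry the same pair of angles. The angles are pairwise distinct, so two sides are adjacent exactly when their pairs intersect. This fixes the cyclic sequence of sides and angles up to reversal, and $Q$ is congruent to~$P$.
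\end{proof}

\section{Passage to general domains and end of the proof}
\label{S.reduction}

To deduce Theorem~\ref{T.main} from Theorem~\ref{T.polygons}, we must show that the unknown domain~$\Om$ is a polygon. If $\Om$ is piecewise smooth with straight corners, convex or not, the coefficient of~$\sqrt t$ in its Dirichlet or Neumann heat trace is a positive multiple of $\int_{\pd\Om}\kappa^2\,ds$~\cite[Section~3]{EGS}. By~\eqref{heat} this coefficient vanishes, so $\Om$ is a polygon. For admissible domains we use the result of Looi and Sher~\cite{LS} stated in the Introduction. A general convex domain need not have a heat expansion. For it we combine Kac's probabilistic formula with the convexity properties of inner parallel bodies.

\begin{proposition}\label{P.convex}
A bounded convex domain~$\Om$ with the Dirichlet spectrum of a polygon is a polygon.
\end{proposition}

\begin{proof}
Let $K:=\overline\Om$, with inradius~$r_0$. For a compact convex set~$L$, put $K\ominus L:=\{x:x+L\subset K\}$ and $v_L(r):=|K\ominus rL|$. As long as $r\diam L<r_0$, one has
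\[
v_L'(r)=-2V(K\ominus rL,L)\,,
\]
where $V$ is the mixed area (see \cite{Matheron} or \cite[Section~7.5]{Schneider}). The family $K\ominus rL$ is decreasing and concave under Minkowski addition, so $v_L'$ is nondecreasing and convex. Therefore
\[
q_L(r):=r^{-2}\big(v_L(r)-|K|+2rV(K,L)\big)
\]
is nonnegative and nondecreasing in this range. Its limit $q(L)$ as $r\downarrow0$ is homogeneous of degree two. It is upper semicontinuous in~$L$, being a decreasing limit of continuous functions. Set
\[
\varrho(L):=|K\ominus L|-|K|+2V(K,L)-q(L)\,.
\]
On $\{\diam L<r_0\}$ this function is nonnegative and lower semicontinuous. Moreover $\varrho(rL)=o(r^2)$ as $r\to0$. Comparison with $r=r_0/(2\diam L)$ gives $q(L)+|\varrho(L)|\leq C(\diam L)^2$ for all~$L$.

Let $\mathcal C$ be the convex hull of a planar Brownian bridge of duration~$1$ with generator~$\Delta$. By the Feynman--Kac formula,
\[
4\pi t\sum_ke^{-\lambda_kt}=\EE\,|K\ominus\sqrt t\,\mathcal C|=|K|-2\sqrt t\,\EE V(K,\mathcal C)+t\,\EE q(\mathcal C)+\EE\varrho(\sqrt t\,\mathcal C)\,.
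\]
The last term is $o(t)$ by dominated convergence, so~\eqref{heat} forces it to be $O(e^{-c/t})$. Since $\diam\mathcal C$ has Gaussian tails, this bound still holds, with a smaller $c>0$, if we restrict the expectation to the event $\sqrt t\diam\mathcal C<r_0$. On that event the integrand is nonnegative.

Fix $\delta\in(0,r_0)$ with $\delta^2<c$, and let $L$ be a segment of length~$\delta$ starting at the origin. If $\varrho(L)>0$, then $\varrho$ has a positive lower bound on a Hausdorff neighborhood of~$L$. By Schilder's theorem, applied to the loop that runs along~$L$ and back, $\sqrt t\,\mathcal C$ lies in this neighborhood with probability at least $e^{-(\delta^2+o(1))/t}$. This contradicts the previous bound. So $\varrho(L)=0$, which implies that $q_L$ is constant and $v_L'$ is affine on $[0,1]$.

Choose coordinates in which $L$ is horizontal. Let $[y_-(r),y_+(r)]$ be the set of heights at which the horizontal section of~$K$ is nonempty and has length at least~$r\delta$. Then $v_L'=-\delta(y_+-y_-)$. As $y_+$ and $-y_-$ are concave, both are affine on $[0,1]$.

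Now let $z$ be an exposed point of~$K$, and choose the direction of~$L$ so that $z$ is the only lowest point. The length of the sections then grows linearly from $0$ to~$\delta$. By convexity, the corresponding cap of~$K$ is a triangle with apex~$z$ and base~$\delta$. So $z$ is an endpoint of a maximal boundary segment of length at least~$\delta/2$. There are only finitely many such segments, and hence finitely many exposed points. By Straszewicz's theorem, $K$ is a polygon.
\end{proof}

This completes the proof of Theorem~\ref{T.main}.

\end{document}
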